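\documentclass[12pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm, mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\B}{{\mathbb B}}
\renewcommand{\O}{{\mathscr O}}
\newcommand{\sS}{{\mathscr S}}
\newcommand{\sF}{{\mathscr F}}
\newcommand{\sB}{{\mathscr B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Holomorphic forms with prescribed product]{Representing de Rham cohomology classes \\ on a Stein manifold by holomorphic forms \\ with prescribed product}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 32Q56. Secondary 32E10, 32E30, 32H02, 32M17, 53D05.}

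\keywords{Stein manifold, de Rham cohomology, prescribed Jacobian, holomorphic volume form, h-principle, Serre fibration, Runge approximation}


\begin{document}

\begin{abstract}
Let $X$ be a Stein manifold of dimension $n\geq 2$ with a holomorphic volume form $\theta$. We prove the parametric h-principle for the equation $\alpha_1\wedge\cdots\wedge\alpha_n=\theta$ in closed holomorphic $1$-forms and, when $n=2q$, for the equation $\omega^q=\theta$ in closed holomorphic $2$-forms. The classes of the forms can be prescribed, subject only to the corresponding equation in cohomology. In particular, $\theta$ is the Jacobian of a holomorphic map $X\to\C^n$ if and only if $\theta$ is exact and $X$ is parallelisable, and every exact holomorphic symplectic form on a Stein surface can be written as $df\wedge dg$. We also determine which maps with Jacobian $1$, injective or not, can be approximated near a polynomially convex set by entire maps with Jacobian $1$. Near a convex set, all of them can.
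\end{abstract}

\maketitle

\noindent
The holomorphic $1$-forms on an open Riemann surface are the subject of three classical theorems. Every de Rham class contains one (Behnke and Stein \cite{BS}). The trivial class contains one that vanishes nowhere (Gunning and Narasimhan \cite{GN}). More generally, the class and the divisor can be chosen independently of each other (Kusunoki and Sainouchi \cite{KS}). Alarc\'on and L\'arusson put the last theorem into homotopy-theoretic form: by a special case of the main result of \cite{AL}, the map that takes a form with a given divisor to its class is a Serre fibration.

On a Stein manifold $X$ of dimension $n\geq 2$, the first theorem follows from Cartan's Theorem B. Forstneri\v c \cite{F03} extended the second by proving the h-principle for $k<n$ pointwise independent exact holomorphic $1$-forms, and Majcen \cite{Ma} treated closed forms in prescribed classes. For $k=n$, and for many other open conditions, convex integration gives solutions on a Stein subdomain isotopic to $X$ \cite{FS, GS}. Existence for $k=n$ on $X$ itself (see \cite[p.~70]{Gr}) and the corresponding approximation property on convex sets are Problems 1 and 2 in \cite{F03}, where the approximation problem for maps with constant Jacobian is also raised.

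The results just mentioned ask for a wedge product to be nonzero. In this paper we prescribe the product exactly. The basic example is the equation
\[ dF_1\wedge\cdots\wedge dF_n=\theta \]
for a holomorphic map $F:X\to\C^n$, where $\theta$ is a \emph{volume form}, that is, a holomorphic $n$-form without zeros. It will not do to fix $n-1$ components and integrate: even on a simply connected domain of holomorphy, $\partial u/\partial z_1=f$ may have no solution \cite{Wa}. Much is known about \emph{injective} volume-preserving maps, through the work of Anders\'en and Lempert \cite{An, AnL}, Forstneri\v c and Rosay \cite{FR}, and, near totally real submanifolds, Forstneri\v c, L\o w, and \O vrelid \cite{FLO}. We know of no earlier general existence theorem for the equation, and of no Runge theorem for its noninjective solutions. We shall see that all the obstructions are topological.

We treat two types of forms at once. Let $X$ be a connected Stein manifold of dimension $n\geq 2$.
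\begin{itemize}
\item[I.] $s=(\alpha_1,\ldots,\alpha_n)$ is an $n$-tuple of $(1,0)$-forms, $\Pi(s)=\alpha_1\wedge\cdots\wedge\alpha_n$, and $H(X)=H^1(X,\C^n)$.
\item[II.] $n=2q$, $s$ is a $(2,0)$-form, $\Pi(s)=s^q$, and $H(X)=H^2(X,\C)$.
\end{itemize}
Fix one of the types. We call $\Pi(s)$ the \emph{product} of $s$, and also write $\Pi$ for the cup product map $H(X)\to H^n(X,\C)$. A \emph{formal structure} is a continuous $s$ whose product has no zeros. A \emph{structure} is a formal structure that is holomorphic and closed. Denote the spaces of these by $\sF(X)$ and $\sS(X)$, respectively. Spaces of forms carry the compact-open topology, and $H(X)$ is topologised as the quotient of the closed holomorphic forms by the exact ones. Let $\sB(X)$ be the space of pairs $(a,\theta)$, where $a\in H(X)$ and $\theta$ is a volume form with $[\theta]=\Pi(a)$. The map that we study is
\[ \pi:\sS(X)\to\sB(X), \qquad s\mapsto([s],\Pi(s)). \]

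\begin{theorem} \label{thm:main}
Let $X$ be a connected Stein manifold of dimension $n\geq 2$, and $Q$ be a subpolyhedron of a finite polyhedron $P$. Let $\sigma:P\to\sF(X)$ and $(a,\theta):P\to\sB(X)$ be continuous maps such that $\Pi\circ\sigma=\theta$ on $P$, $\sigma(Q)\subset\sS(X)$, and $\pi\circ\sigma=(a,\theta)$ on $Q$. Then $\sigma$ can be deformed, with $\sigma\vert_Q$ and $\Pi\circ\sigma$ unchanged throughout, to a continuous map $s:P\to\sS(X)$ with $\pi\circ s=(a,\theta)$ on $P$.
\end{theorem}

Before proving the theorem, we draw some consequences.

\begin{corollary} \label{cor:main}
For $X$ as in Theorem \ref{thm:main},
\begin{enumerate}
\item[(a)] $\pi:\sS(X)\to\sB(X)$ is a Serre fibration,
\item[(b)] for every $(a,\theta)\in\sB(X)$, the inclusion of $\pi^{-1}(a,\theta)$ into the space of formal structures with product $\theta$ is a weak homotopy equivalence,
\item[(c)] $\pi$ is surjective if $X$ has a formal structure.
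\end{enumerate}
\end{corollary}

\begin{proof}
(a) Let $P=[0,1]^k\times[0,1]$ and $Q=[0,1]^k\times\{0\}$, and let $s$ be a lifting over $Q$ of a map $(a,\theta):P\to\sB(X)$. Write $\theta_{p,t}=e^{g_{p,t}}\theta_{p,0}$ with $g$ continuous and $g_{p,0}=0$. Apply the theorem to $\sigma_{p,t}=e^{g_{p,t}/n}s_p$ in type I and to $\sigma_{p,t}=e^{g_{p,t}/q}s_p$ in type II.

(b) Let $P$ be a ball, $Q$ be its boundary, and $(a,\theta)$ be constant.

(c) Let $\sigma\in\sF(X)$ and $(a,\theta)\in\sB(X)$. Since $X$ has the homotopy type of a CW complex of dimension at most $n$, the bundle $TX$ has a topologically trivial summand of rank $1$. Hence it has a continuous automorphism with determinant $\theta/\Pi(\sigma)$. Composing $\sigma$ with it gives a formal structure with product $\theta$, and (b) applies.
\end{proof}

Here is the resulting counterpart of the theorem of Kusunoki and Sainouchi. We call $X$ \emph{parallelisable} if $TX$ is topologically trivial as a complex vector bundle.

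\begin{corollary} \label{cor:existence}
Let $\theta$ be a volume form on a connected Stein manifold $X$ of dimension $n\geq 2$.

{\rm (a)} Classes $a_1,\ldots,a_n\in H^1(X,\C)$ contain closed holomorphic forms with $\alpha_1\wedge\cdots\wedge\alpha_n=\theta$ if and only if $X$ is parallelisable and $a_1\cdots a_n=[\theta]$. In particular, there is a holomorphic map $F:X\to\C^n$ with $dF_1\wedge\cdots\wedge dF_n=\theta$ if and only if $X$ is parallelisable and $\theta$ is exact.

{\rm (b)} If $n=2$ and $\theta$ is exact, then $\theta=df\wedge dg$ for some $f,g\in\O(X)$.

{\rm (c)} If $n=2q$, a class $a\in H^2(X,\C)$ contains a holomorphic symplectic form $\omega$ with $\omega^q=\theta$ if and only if $a^q=[\theta]$ and $X$ has a continuous nondegenerate $(2,0)$-form. For $n=4$ the last condition is automatic, and the space of such forms $\omega$ is path connected.
\end{corollary}

\begin{proof}
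The conditions in (a) and (c) are clearly necessary, and they are sufficient by Corollary \ref{cor:main}(c). In (b), $TX$ has a trivial summand of rank $1$ and trivial determinant, so $X$ is parallelisable. For $n=4$, the formal structures of type II with product $\theta$ are the sections of a bundle whose fibre is a smooth affine quadric in $\C^6$, homotopy equivalent to $S^5$. By obstruction theory, they form a nonempty path connected space. Now use Corollary \ref{cor:main}(b).
\end{proof}

For example, on a domain of holomorphy $X\subset\C^n$ with $H^n(X,\C)=0$, every holomorphic function without zeros is the Jacobian determinant of a holomorphic map $X\to\C^n$.

The proof of Theorem \ref{thm:main} also solves the approximation problem for maps with constant Jacobian. A holomorphic map with Jacobian determinant $1$ will be called \emph{unimodular}.

\begin{theorem} \label{thm:runge}
Let $K\subset\C^n$, $n\geq 2$, be compact and polynomially convex, and let $F$ be a unimodular map from a neighbourhood of $K$ to $\C^n$. Then $F$ is a uniform limit, on some neighbourhood of $K$, of unimodular maps $\C^n\to\C^n$ if and only if, on some neighbourhood of $K$,
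\begin{enumerate}
\item[(i)] the derivative of $F$ is null-homotopic as a map to $SL_n(\C)$, and
\item[(ii)] $F_1\,dF_2\wedge\cdots\wedge dF_n-z_1\,dz_2\wedge\cdots\wedge dz_n$ is exact.
\end{enumerate}
Both conditions hold if $K$ is convex.
\end{theorem}

\begin{remark}
Condition (ii) does not follow from (i): consider $(z_1,z_2+1/z_1)$ near the circle $\{(e^{it},e^{-it}):t\in\R\}$. It is familiar from the injective case (see the erratum to \cite{FR}). It has no analogue for open conditions, and it has to be respected at each stage of the proof of Theorem \ref{thm:main}, although it is invisible in the statement. We do not treat forms $\theta$ with zeros, nor maps preserving a symplectic form in dimension $4$ or more.
\end{remark}

The rest of the paper is devoted to proving the two theorems. The overall scheme, with convex bumps, compositional splitting, and convex integration on handles, is that of \cite{F03}. The idea of extending a map first along spokes and then over the sectors between them is used for maps into manifolds in \cite{AF} and \cite{K3}. In \cite{K3} it is combined with an automorphism of the source to pass from local approximation to polydiscs and then to convex sets; see also \cite{ADGWX}. Our contribution is to carry out such a localisation with unimodular maps only (Steps 2--4 below), and to cross a critical level by alternating Moser's method \cite{Mo} with approximation (Case 2).

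\medskip

\noindent{\em Conventions and standard tools.} From now on, forms and maps are holomorphic unless they are called smooth or formal. They come in continuous families, indexed by a parameter $p$ in a compact subset $P$ of a Euclidean space. We usually suppress $p$. Domains do not depend on $p$ unless we say so. Convergence is uniform in $p$, and on open sets it is locally uniform.

Given a family $\theta$ of volume forms, a \emph{solution} is a family $s$ of structures with $\Pi(s)=\theta$. On $\C^n$ we take $\theta=dz=dz_1\wedge\cdots\wedge dz_n$, unless another $\theta$ is specified. Unimodular maps then pull solutions back to solutions. So do affine automorphisms, up to a constant factor that we tacitly remove.

(A) On a Stein manifold, cohomology is computed by holomorphic forms, and exactness is detected by periods. A continuous linear surjection of Fr\'echet spaces has a continuous right inverse fixing $0$ \cite{Mi}. Therefore primitives, representatives of classes, and solutions of additive Cousin problems can be chosen in families, so as to vanish for those $p$ for which the data vanish, and to tend to $0$ with the data. Linear approximation theorems pass to families by a partition of unity on $P$, and vanishing over a closed subset of $P$ can be preserved.

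(B) (Moser's method.) If $\vartheta$ is a structure or a volume form, then $\xi\mapsto\iota_\xi\vartheta$ is an isomorphism from vector fields onto forms of one degree less ($\C^n$-valued functions in type I). Given a path $\vartheta^t$ with $\dot\vartheta^t=dw^t$, define $\xi^t$ by $\iota_{\xi^t}\vartheta^t=-w^t$. The flow $\varphi^{t,t'}$ of $\xi$ from time $t$ to time $t'$ satisfies $(\varphi^{t,t'})^*\vartheta^{t'}=\vartheta^t$ where it is defined. In particular, if $w_\nu\to0$ on $U$, then on any $U'\Subset U$ there are, for large $\nu$, injective maps $\gamma_\nu\to\id$ with $\gamma_\nu^*(\vartheta+dw_\nu)=\vartheta$. Moreover, $\gamma_\nu=\id$ for those $p$ for which $w_\nu=0$.

(C) (Splicing.) Let $s$ and $s'$ be solutions on a convex open set $V$, for any $\theta$, and let $\chi:P\to[0,1]$ be continuous. Suppose that $s'$ is sufficiently close to $s$ for those $p$ with $0<\chi(p)<1$. Then the product of $(1-\chi)s+\chi s'$ is close to $\theta$. Correcting it by (A) and (B), we obtain a solution on a given $V'\Subset V$ that equals $s$ where $\chi=0$, equals $s'$ where $\chi=1$, and is close to both in between. Here $s$ and $s'$ need only be defined over the supports of $1-\chi$ and $\chi$, respectively.

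The point of the following lemma is that no bound on $g_\nu$ is required away from $C$.

\begin{lemma} \label{lem:glue}
Let $A$ and $B$ be compact sets in a complex manifold with $\overline{A\setminus B}\cap\overline{B\setminus A}=\varnothing$. Suppose that $A$, $B$, and $C=A\cap B$ have bases of Stein neighbourhoods, and that $D=A\cup B$ has a basis of Stein neighbourhoods $\Omega$ for which $H_*(A)\to H_*(\Omega)$ is onto. Let $\theta$ be given near $D$. Let $s$ be a solution near $A$, and let $g_\nu$ be solutions on a fixed neighbourhood of $B$, such that $g_\nu=s+dw_\nu$ and $w_\nu\to0$ on a fixed neighbourhood of $C$.

Then for large $\nu$ there are solutions $s_\nu$ near $D$ which, on a fixed neighbourhood of $A$, are pullbacks of $s$ by maps tending to the identity. For those $p$ for which $w_\nu=0$, we have $s_\nu=s$ near $A$ and $s_\nu=g_\nu$ near $B$.
\end{lemma}

\begin{proof}
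By (B), $s=\gamma_\nu^*g_\nu$ on a fixed neighbourhood of $C$, with $\gamma_\nu\to\id$. We use Forstneri\v c's splitting lemma (\cite[Theorem 4.1]{F03}, \cite[Theorem 9.7.1]{F17}; see also \cite{Si} for parameters). It states that a map $\gamma$ close enough to the identity on a given neighbourhood of $C$ satisfies $\gamma\circ\alpha=\beta$ on a fixed smaller one, where $\alpha$ and $\beta$ are injective maps on fixed neighbourhoods of $A$ and $B$ that depend continuously on $\gamma$ and are the identity when $\gamma$ is.

Thus $\alpha_\nu^*s$ and $\beta_\nu^*g_\nu$ agree near $C$ and define a structure on a fixed neighbourhood $\Omega$ as in the statement. Its product is $\alpha_\nu^*\theta$ near $A$ and $\beta_\nu^*\theta$ near $B$. Hence the product tends to $\theta$ on all of $\Omega$. It has the same periods as $\theta$, since these can be computed near $A$. A correction by (A) and (B) makes it equal to $\theta$.
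\end{proof}

\begin{proposition} \label{prop:convex}
Every solution near a compact convex set $K\subset\C^n$ is a uniform limit on $K$ of entire solutions.
\end{proposition}

\begin{proof}
Say that a solution is \emph{approximable near} a compact set if it is a limit of entire solutions on some neighbourhood of that set.

\smallskip

\noindent{\em Step 1: Every solution $s$ is approximable near each point.} Let the point be $0$. For $t\in[0,1]$, replace each coefficient $f(z)$ of $s$ by $f(tz)$. This gives solutions $s^t$ on a ball about $0$, and $s^0$ is entire, having constant coefficients. Apply (B) with the radial primitives of $\dot s^t$. These vanish at $0$, so the flow exists near $0$ for all times in $[0,1]$, and $s=(\varphi^{1,0})^*s^0$. The flow preserves $dz$, so the fields $\xi^t$ and their Taylor polynomials are divergence free.

By Anders\'en's lemma (\cite{An}; see \cite[Chapter 4]{F17}), the divergence-free polynomial fields of degree at most $k$ lie in the span of finitely many complete divergence-free fields. Approximate $\xi^t$ by a Taylor polynomial, write that as a linear combination of these fields with coefficients continuous in $(p,t)$, and compose their flows as in Euler's method. This gives families of unimodular automorphisms $\psi_\nu$ of $\C^n$ that converge to $\varphi^{1,0}$ on a fixed ball about $0$. There, $\psi_\nu^*s^0\to s$.

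\smallskip

\noindent{\em Step 2: Reduction to slices.} Write points of $\C^n$ as $(x,y)\in\C\times\C^m$, $m=n-1$. We call $(K,L)$ a \emph{cap pair} if $L$ is a compact convex set with nonempty interior, $K=L\cap\{\Re x\leq0\}\neq L$, and
\[ (i\Im x,y)\in L \quad\text{for all } (x,y)\in L\setminus K. \]
We use the same term in other affine coordinates and in lower dimensions. A solution near $K$ \emph{extends approximately} to $L$ if it is a uniform limit on $K$ of solutions defined near $L$. The real numbers $t$ for which $L_t=\{y:(it,y)\in L\}$ is nonempty form a compact interval $I$. We claim:

\emph{If a solution $s$ near $K$ is approximable near every slice $\{it\}\times L_t$, then it extends approximately to $L$.}

By compactness, $I$ has a subdivision $t_0<\cdots<t_l$ such that $L\cap\{x\in i[t_{j-1},t_j]\}$ lies in a convex open set $V_j$ on which $s$ is a limit of entire solutions. Take $\eta>0$ so that $V_j$ contains the $\eta$-neighbourhoods of the slices at $t_{j-1}$ and $t_j$ for each $j$. Here and in Step 3, neighbourhoods in $\C^n$ refer to the maximum norm. Choose $y_j\in L_{t_j}$ and $c>\max_L\Re x$. Let $Z\subset\C$ be the union of $x(K)$ and the spokes $it_j+[0,c]$.

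Define a continuous function $g$ on $[0,c]$ that is $0$ on $[0,\epsilon]$, increases linearly to $G$ on $[\epsilon,2\epsilon]$, and is given by $g(r)=G+iN(r-2\epsilon)$ for $r\geq2\epsilon$. We first choose $G>0$ with $e^{-G/m}\operatorname{diam}L<\eta$, and then $\epsilon$ and $N$ so that
\[ \Big|\int_0^r e^g\Big|\leq(2\epsilon+2/N)e^G<\eta \quad\text{for } r\in[0,c]. \]
The map $y\mapsto y_j+e^{-g(r)/m}(y-y_j)$ takes $L_{t_j}$ into itself for $r\leq2\epsilon$, by convexity, and into the $\eta$-neighbourhood of $y_j$ for $r\geq2\epsilon$.

Regard $g$ and $h=(1-e^{-g/m})y_j$ as functions on the $j^\textrm{th}$ spoke, for each $j$, and extend them by $0$ to the closed $\epsilon$-neighbourhood of $x(K)$. The union of this neighbourhood and the spokes has connected complement. By Mergelyan's theorem, approximate $g$ and $h$ on it by polynomials $\tilde g$ and $\tilde h$, and set
\[ \Psi(x,y)=\Big(it_0+\int_{it_0}^x e^{\tilde g},\ e^{-\tilde g(x)/m}y+\tilde h(x)\Big). \]
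This map is entire and unimodular. If the approximation is good, then $\Psi$ is as close to the identity as we like on a fixed neighbourhood of $K$. By the cap condition, it also takes the part of $L$ over the $j^\textrm{th}$ spoke into the $\eta$-neighbourhood of the slice at $t_j$. Hence $\Psi^*s$ is a solution near $L\cap x^{-1}(Z)$, close to $s$ on $K$. Moreover, $\Psi$ takes the part of $L$ over the left, top, and bottom sides of the rectangle $[0,c]+i[t_{j-1},t_j]$ into $V_j$.

For small $\delta>0$, let
\[ A=L\cap\{\dist(x,Z)\leq2\delta\},\qquad B=L\cap\{\dist(x,Z)\geq\delta\}. \]
Then $\Psi^*s$ is defined near $A$, the set $B$ is a disjoint union of compact sets $B_j$, one over each rectangle, and $\Psi(A\cap B_j)\subset V_j$. Let $g_{j,\nu}$ be entire solutions converging to $s$ on $V_j$. As $V_j$ is convex, $g_{j,\nu}-s$ has primitives on $V_j$ that tend to $0$. Lemma \ref{lem:glue}, applied to $\Psi^*s$ near $A$ and $\Psi^*g_{j,\nu}$ near $B_j$, proves the claim. (Its geometric hypotheses hold because $L$ is convex and each of $A$, $B$, $A\cap B$ is the intersection of $L$ with the preimage of a closed planar set by an entire function. The same will be true in the next step.)

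\smallskip

\noindent{\em Step 3: Products with a polydisc.} We claim:

\emph{If $(K,L)$ is a cap pair with $L=D\times\Delta_1\times\cdots\times\Delta_m$, where $D\subset\C$ and the $\Delta_j$ are closed discs about $0$, then every solution $s$ near $K$ extends approximately to $L$.}

Say that $s$ satisfies $(*_k)$ if it is approximable near each of the sets
\begin{equation} \label{eq:sets}
\{it\}\times\Delta_1\times\cdots\times\Delta_k\times\{y'\},\qquad t\in I,\ y'\in\Delta_{k+1}\times\cdots\times\Delta_m.
\end{equation}
By Step 1, $(*_0)$ always holds. By Step 2, the claim is true under $(*_m)$. So it suffices to prove the claim under $(*_k)$, $k<m$, assuming it for all such pairs under $(*_{k+1})$.

By compactness, there is $\eta>0$ such that $s$ is defined on the $\eta$-neighbourhood of $K$ and is a limit of entire solutions on the $\eta$-neighbourhood of each set \eqref{eq:sets}. Write $w=y_{k+1}$, let $r$ be the radius of $\Delta_{k+1}$, let $b=\eta/2$, and fix
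\[ r<R_0<R_1<R_2<R_3<r+\eta. \]
The following maps leave all coordinates other than $x$ and $w$ unchanged. For large $N$, put
\[ W=w+e^{N(x-b)},\qquad \Phi(x,w)=(x,W), \]
\[ A=L\cap\{|W|\leq R_2\},\qquad B=L\cap\{|W|\geq R_1\}. \]
As $N\to\infty$, the unimodular map $\Phi$ tends to the identity near $K$. We have $\Re x\leq b+O(1/N)$ on $A$ and $\Re x\geq b-O(1/N)$ on $B$. So for large $N$, $K\subset A$, the solution $\Phi^*s$ is defined near $A$, and $\Im x\in I$ on $B$. It is enough to approximate $\Phi^*s$ on $A$ by solutions near $L$.

On the neighbourhood $\{|w|<R_0<|W|\}$ of $B$, let $\ell=-\log(1-w/W)$, with the principal branch, and let
\[ \Lambda(x,w)=(x+\ell/N,\ W\ell). \]
On $B$, both $|\ell|$ and $|W\ell|$ are less than a constant $M$ independent of $N$. The map
\[ \Gamma(x,w)=\big(x-N^{-1}we^{-N(x-b)},\ e^{N(x-b)}\big) \]
is entire and unimodular. Since $W=e^{N(x-b)+\ell}$, we have
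\[ \Gamma\circ\Lambda=\Phi. \]
In particular, $\Lambda$ is unimodular. Let $L'=D'\times\Delta_1'\times\cdots\times\Delta_m'$, where $\Delta'_{k+1}$ has radius $M$, the other radii are those of the $\Delta_j$ increased by $\eta/2$, and $D'$ is the rectangle
\[ b+N^{-1}\log R_0\leq\Re x\leq c,\qquad \dist(\Im x,I)\leq M/N, \]
with $c$ large. Let $K'=L'\cap\{\Re x\leq b+N^{-1}\log R_3\}$. Then $(K',L')$ is a translate of a cap pair. The first component of $\Lambda$ has real part $b+N^{-1}\log|W|$, so $\Lambda$ takes $B$ into the interior of $L'$ and $A\cap B$ into the interior of $K'$.

Now consider a subset of $K'$ of the form
\[ \{x\}\times\Delta'_1\times\cdots\times\Delta'_{k+1}\times\{y''\}. \]
On it, the first component of $\Gamma$ is within $M/(NR_0)$ of $x$, and hence within $b+O(1/N)$ of a single point of $iI$. The $w$-component of $\Gamma$ is \emph{constant}, of modulus at most $R_3$. So for large $N$, $\Gamma$ takes each such subset into the $\eta$-neighbourhood of one of the sets \eqref{eq:sets}. Since $\Gamma$ is entire, $\Gamma^*s$ is a solution near $K'$ that satisfies $(*_{k+1})$.

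Fix such an $N$. By assumption, there are solutions $g_\nu$ near $L'$ that converge to $\Gamma^*s$ on $K'$. On the convex interior of $K'$, the differences have primitives tending to $0$. Lemma \ref{lem:glue}, applied to $\Phi^*s$ near $A$ and $\Lambda^*g_\nu$ near $B$, proves the claim.

\smallskip

\noindent{\em Step 4: Conclusion.} Let $Z\subset\C^k$ be compact and convex. We first show that there are convex bodies $Z\subset Z_0\subset\cdots\subset Z_l$, with $Z_0$ in a given neighbourhood of $Z$ and $Z_l$ containing a given ball, and cap pairs $(Z_j^-,Z_j)$ in suitable affine coordinates, such that
\[ Z\subset Z_j^-\subset Z_{j-1},\qquad j=1,\ldots,l. \]
Take a smooth exhaustion $\rho$ of $\C^k$ with positive definite real Hessian, negative on $Z$, such that $Z_0=\{\rho\leq0\}$ lies in the neighbourhood. Let $Z_l=\{\rho\leq c\}$ contain the ball. Choose finitely many smooth functions $\chi_i\geq0$, with supports of diameter less than $h$, whose sum is at most $1$ and equals $1$ on $Z_l$. For small $\delta$ dividing $c$, let the $Z_j$ be the sets
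\begin{equation} \label{eq:bumps}
\{\rho\leq t+\delta(\chi_1+\cdots+\chi_i)\},
\end{equation}
$t=0,\delta,\ldots,c-\delta$, in increasing order and without repetitions. They are $C^2$-close to sublevel sets of $\rho$. So they are convex, and there is $r>0$, depending only on $\rho$ and $c$, such that each boundary point of each $Z_j$ lies on an inscribed ball of radius $r$. We take $h$ less than both $r$ and $\dist(Z,\partial Z_0)$.

Choose a boundary point of $Z_j$ outside $Z_{j-1}$. After a unitary change of coordinates and a translation, $\Re x$ attains its maximum on $Z_j$ at this point, and the maximum is $h$. Let $Z_j^-=Z_j\cap\{\Re x\leq0\}$. Then $Z\subset Z_j^-\subset Z_{j-1}$ by the choice of $h$. If $v$ is the outer unit normal at a boundary point with $\Re x\geq0$, the inscribed ball at that point shows that $r-r\Re v_1\leq h$, so $\Re v_1>0$. Hence one cannot leave $Z_j$ by decreasing $\Re x$ while $\Re x\geq0$. This is the cap condition.

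Taking $k=1$ and using Step 3, we can enlarge the factors of a polydisc one at a time. So a solution near a closed polydisc can be approximated on it by solutions near an arbitrarily large one. Iterating with summable errors proves the proposition for polydiscs.

Finally, we prove it for $K=Z\times\Delta$, where $Z\subset\C^k$ is convex and $\Delta\subset\C^{n-k}$ is a polydisc, by induction on $k$. We have just settled $k=0$. For $k\geq1$, each slice of the cap pair $(Z_j^-\times\Delta,Z_j\times\Delta)$ has arbitrarily small neighbourhoods that are products of a convex set in $\C^{k-1}$ and a polydisc. By the induction hypothesis, Step 2 applies to every solution near $Z_j^-\times\Delta$. In $l$ steps we reach $Z_l\times\Delta$, which we may assume contains a polydisc containing $K$. The case $k=n$ is the proposition.
\end{proof}

Since our volume forms depend on $p$, we need to let the convex set do the same. Let $\B_R$ denote the open ball of radius $R$ about $0$.

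\begin{lemma} \label{lem:moving}
Let $K_p\subset\C^n$, $p\in P$, be nonempty compact convex sets, continuous in the Hausdorff metric. Let $s$ be a solution with $s_p$ defined on the $\eta$-neighbourhood of $K_p$, and let $\B_R$ contain all these neighbourhoods. Then there are solutions on $\B_R$ that approximate $s_p$ on $K_p$ arbitrarily well, uniformly in $p$.
\end{lemma}

\begin{proof}
Say $P\subset\R^k$ and let $l=2^k$. For $0\leq j\leq l$, let $K_p^j$ be the closed neighbourhood of $K_p$ of radius $(l-j)\eta/(l+1)$. Divide $\R^k$ into small closed cubes, coloured with $l$ colours so that cubes of the same colour are disjoint. If the cubes are small enough, the part of $P$ in a cube of colour $j$ has a compact neighbourhood $N$ in $P$ for which there is a convex body $Z$ with
\[ K_p^j\subset Z\subset\operatorname{int}K_p^{j-1}\quad\text{for all } p\in N. \]
We take the sets $N$ of the same colour to be disjoint. Let $P_j$ be the part of $P$ covered by the first $j$ colours. We show by induction that, over some compact neighbourhood $N_j$ of $P_j$ and for all large $R$, $s_p$ can be approximated on $K_p^j$ by solutions on $\B_R$. For $j=0$ there is nothing to prove.

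Choose compact neighbourhoods $M_1$, $M_2$, $M_3$ of $P_{j-1}$, each in the interior of the next, with $M_3$ in the interior of $N_{j-1}$. For each cube of colour $j$, write $\ell Z$ for the dilation of $Z$ by $\ell$ about a chosen interior point. Take $\ell_0$ so that every $\ell_0Z$ contains $\B_{R+1}$. Let $g$ be an approximation over $N_{j-1}$ given by the induction hypothesis, on a ball containing every $\ell_0Z$.

Over $N$, splice $g$ and $s$ to get a solution $s'$ near $Z$ that is close to $s$ and equals $g$ over $M_3$. Let $\ell:N\to[1,\ell_0]$ be continuous, equal to $\ell_0$ on $M_2$, and equal to $1$ off $M_3$. Then $s'_p$ is defined near $\ell(p)Z$. After rescaling by $\ell(p)$, Proposition \ref{prop:convex} gives an entire solution $g'$ over $N$ with $g'_p$ close to $s'_p$ on $\ell(p)Z$. Over $M_2$, it is as close to $g$ on $\B_{R+1}$ as we like. A second splicing gives a solution on $\B_R$ over $N$ that is close to $s$ on $Z$ and equals $g$ over $M_1$. These solutions and $g$ fit together over the union $N_j$ of $M_1$ and the sets $N$ of colour $j$.
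\end{proof}

We now set up the global argument. Let $X$, $P$, and $Q$ be as in Theorem \ref{thm:main}. Fix a family $\kappa$ of closed forms on $X$ of the chosen type, and a family $\lambda$ of $(n-1)$-forms, vanishing over $Q$, such that
\[ \theta=\Pi(\kappa)+d\lambda \]
has no zeros. We look for solutions $s=\kappa+du$. Put
\[ \Pi_s'(w)=\sum_{j=1}^n(-1)^{j-1}w_j\,\alpha_1\wedge\cdots\wedge\widehat{\alpha_j}\wedge\cdots\wedge\alpha_n \]
in type I, and $\Pi'_s(w)=q\,w\wedge s^{q-1}$ in type II. Then $\Pi'_s(\iota_\xi s)=\iota_\xi\Pi(s)$. The $(n-1)$-form
\[ T(u)=\int_0^1\Pi'_{\kappa+r\,du}(u)\,dr \]
satisfies $dT(u)=\Pi(\kappa+du)-\Pi(\kappa)$. For a path $u^t$, we have
\begin{equation} \label{eq:variation}
\frac{d}{dt}T(u^t)\equiv\Pi'_{\kappa+du^t}(\dot u^t)\quad\text{modulo exact forms},
\end{equation}
because, by the Leibniz rule, the $t$-derivative of the integrand differs by an exact form from $\frac{d}{dr}\big(r\,\Pi'_{\kappa+r\,du^t}(\dot u^t)\big)$.

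We call $u$ \emph{admissible}, or \emph{$\lambda$-admissible}, if $u=0$ over $Q$ and $T(u)-\lambda$ is exact. Then $\kappa+du$ is a solution. A \emph{formal solution} is a family of formal structures with product $\theta$ that equals $\kappa$ over $Q$.

Admissibility is compatible with Moser's method. Let $\lambda^t$ be a piecewise linear path of $(n-1)$-forms, vanishing over $Q$, such that $\theta^t=\Pi(\kappa)+d\lambda^t$ has no zeros. Let $\iota_{\xi^t}\theta^t=-\dot\lambda^t$, with flow $\varphi$ as in (B). If $u$ is $\lambda^{t'}$-admissible, put
\begin{equation} \label{eq:transport}
s^t=(\varphi^{t,t'})^*(\kappa+du),\qquad u^t=u-\int_{t'}^t\iota_{\xi^r}s^r\,dr
\end{equation}
on an open set where these are defined. Then $\Pi(s^t)=\theta^t$ and $\dot s^t=-d\iota_{\xi^t}s^t$, so $s^t=\kappa+du^t$. By \eqref{eq:variation}, $\frac d{dt}T(u^t)\equiv-\iota_{\xi^t}\theta^t=\dot\lambda^t$. Hence $u^t$ is $\lambda^t$-admissible. We call it the \emph{transport} of $u$ from time $t'$ to time $t$.

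Both of our theorems are special cases of the following one.

\begin{theorem} \label{thm:technical}
Let $\sigma$ be a formal solution on $X$, let $K\subset X$ be compact and $\O(X)$-convex, possibly empty, and let $u$ be admissible near $K$ with $\sigma=\kappa+du$ there. Then there is an admissible $\tilde u$ on $X$, as close to $u$ on $K$ as desired, such that $\kappa+d\tilde u$ is homotopic to $\sigma$ through formal solutions.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (A), choose a family $\kappa$ of closed forms representing $a$. Over $Q$, the difference $\sigma-\kappa$ is exact. Extend it to a family of exact forms over $P$, using a neighbourhood retraction onto $Q$ and a cut-off function, and add this to $\kappa$. Now $\kappa=\sigma$ over $Q$. By (A), $\theta-\Pi(\kappa)$ has a primitive $\lambda$ that vanishes over $Q$. Apply Theorem \ref{thm:technical} with $K=\varnothing$.
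\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:runge}]
Conditions (i) and (ii) hold for entire unimodular maps and pass to uniform limits on a smaller neighbourhood. For the converse, let $P$ be a point, $Q=\varnothing$, $\kappa=0$, $\lambda=z_1\,dz_2\wedge\cdots\wedge dz_n$, and $u=F$, in type I. As $T(F)$ differs from $F_1\,dF_2\wedge\cdots\wedge dF_n$ by an exact form, (ii) says that $F$ is admissible. By (i), $dF$ agrees near $K$ with a formal solution on $\C^n$. Apply Theorem \ref{thm:technical} to a small compact polynomially convex neighbourhood of $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:technical}]
Take a smooth strongly plurisubharmonic Morse exhaustion $\rho$ of $X$, negative on $K$, such that the hypotheses on $u$ hold near $\{\rho\leq0\}$. We may assume that $0$ is a regular value, that the critical points lie on distinct levels, and that $\rho$ is in quadratic normal form near each of them \cite[Section 3.10]{F17}. Choose regular values $0=c_0<c_1<\cdots$, tending to infinity, with at most one critical value between consecutive ones, and let $A_j=\{\rho\leq c_j\}$.

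Given $\epsilon_0>0$, and starting with $u_0=u$ and $\sigma_0=\sigma$, we shall construct admissible $u_j$ near $A_j$ and formal solutions $\sigma_j$ on $X$ with the following properties.
\begin{itemize}
\item[\rm (1$_j$)] $\sigma_j=\kappa+du_j$ near $A_j$.
\item[\rm (2$_j$)] $|u_j-u_{j-1}|<2^{-j}\epsilon_0$ on $A_{j-1}$.
\item[\rm (3$_j$)] There is a homotopy of formal solutions from $\sigma_{j-1}$ to $\sigma_j$ that stays within $2^{-j}$ of $\sigma_{j-1}$ on $A_{j-1}$.
\end{itemize}
Then $\tilde u=\lim u_j$ is admissible, and the concatenation of the homotopies converges to $\kappa+d\tilde u$. This proves the theorem.

The homotopies will come from the following observation. Let $\sigma$ be a formal solution on $X$, and let $s'$ be a solution near a compact set $S$, equal to $\kappa$ over $Q$. Suppose that on $S$ there is a homotopy of formal structures from $\sigma$ to $s'$, fixed over $Q$, along which $\log(\Pi/\theta)$ has a continuous branch vanishing at both ends. Such a homotopy extends to a neighbourhood of $S$, where it can be rescaled to have product $\theta$. Multiplying the time variable by a cut-off function, we get a homotopy of formal solutions on $X$ from $\sigma$ to one that equals $s'$ near $S$. Wherever the given homotopy stays close to $\sigma$, so does the new one.

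\medskip

\noindent{\em Case 1: The noncritical case.} We prove slightly more than is needed at once. Let $\rho$ be any smooth strongly plurisubharmonic function on an open subset of $X$, with no critical values in $[c,c']$, such that $\{\rho\leq c''\}$ is compact for some $c''>c'$. Assume only that $\lambda$ is defined, with $\theta$ free of zeros, near $\{\rho\leq c'\}$. We claim:

\emph{Every admissible $u$ near $\{\rho\leq c\}$ is a limit, on a neighbourhood of this set, of admissible families defined near $\{\rho\leq c'\}$.}

Let $U=\{\rho<c+\epsilon\}$ and $U'=\{\rho<c'+\epsilon\}$, where $\epsilon$ is so small that the hypotheses persist for $c+\epsilon$ and $c'+\epsilon$. We first approximate $s=\kappa+du$ on $U$ by solutions on $U'$ that are cohomologous to $\kappa$ and equal $\kappa$ over $Q$.

About each point of $\overline{U'}\setminus U$ there are coordinates $z$ in which the second-order Taylor polynomial of $\rho$ is the sum of a constant, $\Re z_1$, and a positive definite Hermitian form. Write $\theta_p=f_p\,dz$ and put
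\[ \zeta_p(z)=\Big(z_1,\ \int_0^{z_2}f_p(z_1,w,z_3,\ldots,z_n)\,dw,\ z_3,\ldots,z_n\Big). \]
Near $0$, these are coordinates in which $\theta_p$ is the standard volume form. The first coordinate is unchanged, so $\rho$ and $|z|^2$ have positive definite real Hessians with respect to $z$ and every $\zeta_p$, on a neighbourhood of $0$ independent of $p$. Cover $\overline{U'}\setminus U$ by finitely many much smaller balls $W_i=\{|z|<r_i\}$ in such charts. Take smooth $\chi_i\geq0$, compactly supported in $W_i$, whose sum is at most $1$ and equals $1$ near $\overline{U'}\setminus U$.

For small $\delta$ dividing $c'-c$, the sets \eqref{eq:bumps}, now with $t$ starting at $c+\epsilon$, are strongly pseudoconvex and lead from $\overline U$ to $\overline{U'}$. Let $A\subset D$ be consecutive ones, differing by the term $\delta\chi_i$. Then $A$ is a deformation retract of $D$. The sets $B=D\cap\overline W_i$ and $C=A\cap\overline W_i$ are convex with respect to $z$ and every $\zeta_p$, and $A$, $B$ satisfy the geometric hypotheses of Lemma \ref{lem:glue}. Suppose that we have reached a solution $s$ near $A$ with the required properties.

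For $p$ near $Q$, $\lambda_p$ is small near $B$, so (B) turns $\kappa$ into a solution $\kappa'$ near $B$, equal to $\kappa$ over $Q$. Splicing over a small neighbourhood of $Q$, we get a solution $s'$, as close to $s$ as we like on a fixed neighbourhood of $C$, that equals $\kappa'$ over an open neighbourhood $N$ of $Q$. Let $\chi:P\to[0,1]$ be continuous, supported in $N$, and equal to $1$ near $Q$. Apply Lemma \ref{lem:moving} to $s'$ in the coordinates $\zeta_p$, taking $K_p$ to be a closed neighbourhood, of small fixed radius, of
\[ (1-\chi(p))\,\zeta_p(C)+\chi(p)\,\zeta_p(B). \]
The result is close to $s$ near $C$ for all $p$, and close to $\kappa'$ near $B$ where $\chi=1$, so we can splice it with $\kappa'$ there. In this way we obtain solutions $g_\nu$ on a fixed neighbourhood of $B$, equal to $\kappa$ over $Q$, that converge to $s$ on a fixed convex neighbourhood of $C$. Lemma \ref{lem:glue} now gives solutions near $D$ that approximate $s$ near $A$ and equal $\kappa$ over $Q$. They are cohomologous to $\kappa$, since periods can be computed in $A$.

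After finitely many such steps we have the desired solutions $s_\nu$ on $U'$. By (A), $s_\nu=s+dw_\nu$ on $U$ with $w_\nu\to0$, and $s_\nu=\kappa+du_\nu$ on $U'$, where $w_\nu$ and $u_\nu$ vanish over $Q$. The form $u_\nu-u-w_\nu$ is closed on $U$. Since $U$ is Runge in $U'$ and the inclusion is a homotopy equivalence, closed forms on $U$ are limits of closed forms on $U'$. Subtracting such forms from $u_\nu$, we may assume that $u_\nu\to u$ on $U$.

It remains to restore admissibility. The forms $T(u_\nu)-\lambda$ are closed on $U'$. Their periods can be computed in $U$, so they tend to $0$. By (A), their classes have representatives $\mu_\nu\to0$ on $U'$, vanishing over $Q$. Thus $u_\nu$ is $(\lambda+\mu_\nu)$-admissible. Transport it along the segment from $\lambda+\mu_\nu$ to $\lambda$. The vector fields involved tend to $0$ on $U'$. So for large $\nu$ the result is defined and admissible near $\{\rho\leq c'\}$, and it converges to $u$ near $\{\rho\leq c\}$. This proves the claim.

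Now let $\sigma$ be a formal solution on $X$ that equals $\kappa+du$ near $\{\rho\leq c\}$, and let $u'$ be a good approximation given by the claim. On $\{\rho\leq c\}$, join $\sigma$ to $\kappa+du'$ by a rescaled segment, and over $Q$ use the constant homotopy. The union of $P\times\{\rho\leq c\}$ and $Q\times\{\rho\leq c'\}$ is a deformation retract of $P\times\{\rho\leq c'\}$, and formal solutions are sections of a fibre bundle. Hence the homotopy extends to one between $\sigma$ and $\kappa+du'$ on $\{\rho\leq c'\}$. By the observation above, this completes the inductive step in the noncritical case.

\medskip

\noindent{\em Case 2: The critical case.} Return to the exhaustion $\rho$, and add a constant to it so that the critical value to be crossed is $0$. Let $k\leq n$ be the index of the critical point. In the normal coordinates, $\rho=-|x|^2$ on $\R^k\subset\R^n\subset\C^n$. For small $c>0$, let $E=\{x\in\R^k:|x|^2\leq c\}$. By \cite[Section 6]{F03} or \cite[Section 3.11]{F17}, there are $c'\in(0,c)$ and a smooth strongly plurisubharmonic function $\tau\geq\rho$ on $\{\rho<3c\}$, with no critical values in $(0,3c)$, such that the sets $A=\{\rho\leq-c'\}$ and $S=\{\tau\leq0\}$ satisfy
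\[ \{\rho\leq-c\}\cup E\subset S\subset A\cup E,\qquad \{\rho\leq c\}\subset\{\tau\leq2c\}. \]
(If $k=0$, take $\tau=\rho$ on the component containing the critical point and $\tau=\rho+c/2$ elsewhere.) We take $c$ so small that $A_{j-1}\subset\{\rho\leq-2c\}$ and $\{\rho\leq3c\}\subset A_j$.

By Case 1, we may assume that we have an admissible $u$ near $A$ and a formal solution $\sigma$ on $X$ that equals $\kappa+du$ near $A$. It suffices to pass from $A$ to $S$, with approximation on $\{\rho\leq-2c\}$. Case 1, applied first to $\tau$ and then to $\rho$, will take us on to $A_j$.

\smallskip

\noindent{\em Case 2.1: Smooth extension over the handle.} Let $M$ be a small compact neighbourhood of $E$ in $\R^n$. Restriction identifies $(r,0)$-forms along $M$ with complex $r$-forms on $M$. Consider the open differential relations
\[ \Pi(\kappa+dv)\neq0\qquad\text{and}\qquad\theta+d\mu\neq0 \]
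for smooth forms $v$ and $\mu$ on $M$. On a principal subspace, $dv$ or $d\mu$ varies by terms $\ell\wedge w$, where $\ell$ is a fixed real covector. As $\ell\wedge\ell=0$, the left-hand sides are complex affine functions of $w$. So each relation meets a principal subspace in the empty set, the whole space, or the complement of a complex hyperplane. Both relations are therefore ample. By Gromov's convex integration theorem (\cite[Section 2.4]{Gr}, \cite[Theorem 18.4.1]{EM}), open ample relations of first order satisfy the parametric h-principle, relative to both the domain and the parameter.

The first relation yields a smooth $v$ on $M$, equal to $u$ near $A\cap M$ and to $0$ over $Q$, and a homotopy $\sigma^t$ of formal structures on $M$ from $\sigma$ to $\kappa+dv$, fixed near $A\cap M$ and over $Q$.

Here admissibility is needed. Write $T(u)-\lambda=d\beta$ near $A$, with $\beta=0$ over $Q$, and extend $\beta$ smoothly to $M$ by a cut-off function. The smooth form
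\[ \mu^1=T(v)-\lambda-d\beta \]
vanishes near $A\cap M$ and over $Q$, and $\theta+d\mu^1=\Pi(\sigma^1)$. Apply the h-principle for the second relation to the formal data $\Pi(\sigma^t)$, with parameter space $P\times[0,1]$. We get a path of smooth forms $\mu^t$ from $0$ to $\mu^1$, vanishing near $A\cap M$ and over $Q$, such that $\theta+d\mu^t$ has no zeros. As paths of $n$-forms without zeros, $\theta+d\mu^t$ and $\Pi(\sigma^t)$ are homotopic with fixed ends. We may take $\mu^t$ to be piecewise linear in $t$, with vertices at $t=i/l$, $i=0,\ldots,l$. The number $l$ is now fixed.

\smallskip

\noindent{\em Case 2.2: Holomorphic approximation.} There are forms $\tilde v$, holomorphic near $S$, that approximate $u$ on a fixed neighbourhood of $S\cap A$, and $v$ in the $C^1$ sense on a fixed neighbourhood of $E$ in $M$. We recall the standard argument, which passes to families by (A).

By the Oka--Weil theorem, approximate $u$ near $A$ by a form $u'$ on $X$. For a suitable fixed cut-off function $\chi$ with compact support in $\operatorname{int}M\setminus A$, the smooth form $u'+f$, where $f=\chi(v-u')$, is close to $v$ near $E$. The convolutions $f_\nu$ of the coefficients of $f$ with the normalised Gaussians $e^{-\nu(z_1^2+\cdots+z_n^2)}$ are entire. They converge to $f$ in $C^1(\R^n)$, and to $0$ on
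\[ G=\{|\Im z|<\dist(\Re z,\operatorname{supp}\chi)\}. \]
Choose $-c'<b_1<b_2$ with $\rho>b_2$ on $\operatorname{supp}\chi$. Cover the Stein neighbourhood $\Omega=\{\tau<\epsilon\}$ of $S$ by $\Omega_1=\Omega\cap\{\rho<b_2\}$ and $\Omega_2=\Omega\cap\{\rho>b_1\}$. For small $\epsilon$, $\Omega_2$ lies in the chart and $\Omega_1\cap\Omega_2\subset G$. By (A), $f_\nu=h_{1,\nu}-h_{2,\nu}$ there, with $h_{i,\nu}\to0$ on $\Omega_i$. For large $\nu$, let $\tilde v$ be $u'+h_{1,\nu}$ on $\Omega_1$ and $u'+f_\nu+h_{2,\nu}$ on $\Omega_2$.

In the same way, approximate the vertices $\mu^{i/l}$, $0<i<l$, extended by $0$ near $A$, by forms $\tilde\mu_i$ holomorphic near $S$. Approximate $\beta$ near $A$ by a form $\tilde\beta$ on $X$, and put
\[ \tilde\mu_0=0,\qquad\tilde\mu_l=T(\tilde v)-\lambda-d\tilde\beta. \]
All these forms are taken to vanish over $Q$. Let $\lambda^t$ be the piecewise linear path with $\lambda^{i/l}=\lambda+\tilde\mu_i$, and let $\theta^t=\Pi(\kappa)+d\lambda^t$. Note that $\theta^1=\Pi(\kappa+d\tilde v)$. If the approximations are good, we have the following.
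\begin{itemize}
\item[\rm (a)] $\lambda^0=\lambda$, and $\tilde v$ is $\lambda^1$-admissible near $S$.
\item[\rm (b)] $\theta^t$ is close to $\theta$ on $S\cap A$ and to $\theta+d\mu^t$ on $E$, so it has no zeros near $S$.
\item[\rm (c)] $\tilde v-u$ and $\dot\lambda^t$ are as small as we like on $\{\rho\leq-c\}$.
\end{itemize}

\smallskip

\noindent{\em Case 2.3: Return to the given volume form.} We cannot simply transport $\tilde v$ from time $1$ to time $0$, because the flow may leave the thin neighbourhood of $E$ on which it is defined. We therefore transport a little at a time and use Case 1 to recover the lost domain.

Take $\delta>0$ so small that (a) holds, and $\theta^t$ has no zeros, near $S_2=\{\tau\leq2\delta\}$. Let $S_1=\{\tau\leq\delta\}$. Choose $1=t_0>t_1>\cdots>t_N=0$ so that for $t\in[t_{i+1},t_i]$, the flow $\varphi^{t,t_i}$ is defined near $S_1$ with values in the interior of $S_2$. This subdivision depends only on the path $\lambda^t$ and the two sets, and not on the form to be transported.

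Set $v_0=\tilde v$. Suppose that $v_i$ is $\lambda^{t_i}$-admissible near $S_2$. Its transport to time $t_{i+1}$ is $\lambda^{t_{i+1}}$-admissible near $S_1$. By the claim in Case 1, for $\tau$ and $\lambda^{t_{i+1}}$, it can be approximated near $S_1$ by a $\lambda^{t_{i+1}}$-admissible $v_{i+1}$ defined near $S_2$. After $N$ steps we have a $\lambda$-admissible $v_N$ near $S_2$.

By (c), the flow moves points of $\{\rho\leq-3c/2\}$ very little over the whole time interval, and keeps them in $\{\rho<-c\}\subset S_1$. On $\{\rho<-3c/2\}$, the transport of $\tilde v$ from time $1$ to any time $t$ is thus defined and close to $u$. By \eqref{eq:transport}, transports are continuous in the form being transported, and successive transports compose. Since the $N$ approximations can be made arbitrarily good, each $v_i$ and its transports to times in $[t_{i+1},t_i]$ are close to $u$ on a fixed neighbourhood of $\{\rho\leq-2c\}$.

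Finally, on $S$ we join $\sigma$ to $\kappa+dv_N$ as follows. First use $\sigma^t$, which is constant on $S\cap A$, then the short segment to $\kappa+d\tilde v$, and then the paths $s^t$ of \eqref{eq:transport}, with a short segment for each approximation. This homotopy of formal structures is fixed over $Q$ and stays close to $\sigma$ on $\{\rho\leq-2c\}$. On $S\cap A$, its product stays close to $\theta$. On $E$, its product follows $\Pi(\sigma^t)$ and returns along a path close to $\theta+d\mu^t$, so it traces a null-homotopic loop at each point. The observation made before Case 1 therefore applies.

This finishes the critical case, and with it the induction.
\end{proof}

\end{document}
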